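\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent{\bf Proof }}{\hfill $\Box$\medskip}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\rE}{\mathcal{E}}
\newcommand{\rF}{\mathcal{F}}
\newcommand{\rM}{\mathcal{M}}
\newcommand{\rN}{\mathcal{N}}
\newcommand{\rS}{\mathcal{S}}
\newcommand{\rT}{\mathcal{T}}
\newcommand{\rV}{\mathcal{V}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\dg}{{\rm d}}
\newcommand{\od}{{\rm o}}
\newcommand{\e}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

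\title{Almost Sure Central Limit Theorems\\ for Noisy Quantum Random Walks\\ in a Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Central Limit Theorems known for open or noisy quantum random walks describe an averaged state, in a medium which is either homogeneous or itself averaged out. We prove that neither homogeneity nor averaging is needed. We consider a unitary quantum walk on $\ZZ^d$, in an ergodic space-time environment, perturbed by a local non-degenerate noise of fixed, arbitrarily small strength. For almost every environment and almost every realization of the noise, the position distribution of the wave function, rescaled by $\sqrt n$, converges to a deterministic non-degenerate Gaussian distribution. This applies to the Hadamard walk and to disordered coined walks with random phases. It also applies to the Anderson model, in every dimension and at every disorder strength, perturbed by a white noise or by independent Markov jump potentials. As an application we obtain a quenched invariance principle for the measurement records of the associated Open Quantum Random Walks.

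We then identify the interference pattern which survives at the scale of the lattice. Up to a global phase, the wave function multiplied by $n^{d/4}$ converges in law to a field of independent complex Gaussian variables, whose variance is given by the heat kernel.
\end{abstract}

\tableofcontents

\section{Introduction}

A unitary quantum random walk on $\ZZ^d$ is a sequence of unit vectors
$$
\psi_{n+1}=U_n\psi_n
$$
in $\CC^q\otimes\ell^2(\ZZ^d)$, where each $U_n$ moves the walker over a short distance. The numbers $|\psi_n(x)|^2$ give the distribution of the walker at time $n$. Interferences make this distribution very different from a classical one. The Hadamard walk spreads over distances of order $n$, with a non-Gaussian limit (\cite{Kon}). In a static disordered medium a quantum walk may not spread at all (\cite{JM}, \cite{ASW}).

Contact with the outside world is expected to restore ordinary diffusion. For the Open Quantum Random Walks of \cite{APSS} this was confirmed by Attal, Guillotin-Plantard and Sabot \cite{AGS}. They proved a Central Limit Theorem for homogeneous walks by solving a Poisson equation, and the homogeneous theory was completed in \cite{CP} and \cite{CGM}.

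A parallel line of work keeps the $U_n$'s unitary but lets them fluctuate randomly in time. The mean state $\EE\,|\psi_n\rangle\langle\psi_n|$ then follows an open dynamics. Its diffusive behavior was established for the lattice Schr\"odinger equation in \cite{OE} and \cite{KS}, and for quantum walks in \cite{ACM} and \cite{HJ}. Schenker \cite{Sch} included a static random potential and obtained a Central Limit Theorem after averaging over both the noise and the potential. Fr\"ohlich and Schenker \cite{FS} proved that the disorder-averaged second moment grows linearly in a related Lindblad model.

These results leave open whether the Gaussian belongs to the walk or only to the average. A wave packet which stays narrow, while its center wanders from one realization to another, would have the same mean distribution. For individual realizations, the results we know of are the absence of bound states (Pillet \cite{Pil}) and upper and lower bounds on the moments (Tcheremchantsev \cite{Tch}). In the theory of waves in random media it is further conjectured that the wave itself becomes a complex Gaussian field. Self-averaging and Gaussian statistics have been proved in weak coupling or high frequency scalings, without static disorder (\cite{BKR}, \cite{GK}, \cite{BN}).

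\smallskip
We answer both questions on the lattice, at fixed noise strength and in an ergodic medium. We show that there is a deterministic positive definite matrix $\Sigma$ such that, for almost every medium and almost every realization of the noise,
$$
\sum_x |\psi_n(x)|^2\,\delta_{x/\sqrt n}\ \longrightarrow\ \rN(0,\Sigma)
$$
for every initial state (Theorem \ref{T:main}). We also show that, in almost every medium, in law and up to a global phase,
$$
n^{d/4}\,\psi_n(x)\ \approx\ \sqrt{q^{-1}g_\Sigma(x/\sqrt n)}\ Z_x\,,
$$
where $g_\Sigma$ is the density of $\rN(0,\Sigma)$ and the $Z_x$'s are independent standard complex Gaussian variables (Theorem \ref{T:amp}). Thus the walk is classical at scale $\sqrt n$, while interferences remain fully developed at scale 1.

Unitarity plays the role of a divergence-free condition in our proofs, so we do not cover every Open Quantum Random Walk in a random environment. Some restriction is unavoidable, since Sinai's walk \cite{Sin} is one of them. We obtain no rate of convergence.

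\smallskip
The plan is the following. Section \ref{S:not} fixes the notations. Section \ref{S:model} presents the walks, our two hypotheses and the examples. In Section \ref{S:bounds} we prove diffusive bounds for $k$ copies of the walk driven by the same noise, by carrying over to density matrices the methods of Nash \cite{Nas}, Davies \cite{Dav} and Grigor'yan \cite{Gri}. We deduce from them a concentration inequality. The use of several copies to remove an average is familiar for classical walks (see \cite{RS}).

Section \ref{S:CLT} contains the Central Limit Theorem. As in \cite{AGS} the covariance comes from a Poisson equation, which we solve approximately by the resolvent method of classical homogenization (\cite{LOY}, \cite{KLO}). Section \ref{S:rec} deals with measurement records. In Section \ref{S:amp} we combine the Central Limit Theorems of the walk and of its time reversal to obtain the Gaussian limit of the amplitudes.

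\section{General Notations}\label{S:not}

We put $\rV=\ZZ^d\times\{1,\ldots,q\}$ and $\hh=\ell^2(\rV)$, with canonical basis $(\delta_x)$ and matrix units $E_{xy}=|\delta_x\rangle\langle\delta_y|$. When a point of $\RR^d$ is expected, $x=(z,\alpha)$ stands for $z$. We write $x\sim y$ if $x\neq y$ and $|x-y|\leq1$. The position operator is $X=(X_1,\ldots,X_d)$. For a unit vector $\varphi$ we put
$$
\mu_N(\varphi)=\sum_{x\in\rV}|\varphi(x)|^2\,\delta_{x/N}\,.
$$
The scale $N$ always runs over the square roots of the positive integers. We denote by $\|\cdot\|_\infty$ the operator norm and by $\|\cdot\|_2$ the Hilbert-Schmidt norm, with scalar product $\ps ZY=\tr(Z^*Y)$.

\smallskip
Let $\hh_k$ be the symmetric subspace of $\hh^{\otimes k}$. Its canonical orthonormal basis is indexed by the unordered $k$-tuples $\eta$ of points of $\rV$, repetitions allowed. We write $\eta\sim\eta'$ if $\eta'$ is obtained by moving one point of $\eta$ to a neighbor. For $K$ bounded on $\hh$, let $K^{(k)}$ be the sum of the $k$ copies of $K$ acting on $\hh_k$. For a unitary $U$ and an operator $Y$ on $\hh_k$ we put $Y^U=U^{\otimes k}Y(U^*)^{\otimes k}$.

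A Hilbert-Schmidt operator on $\hh_k$ splits into its diagonal and off-diagonal parts, $Y=Y^\dg+Y^\od$. Its \emph{energy} is
$$
\rE(Y)=\|Y^\od\|_2^2+\sum_{\eta\sim\eta'}|Y(\eta,\eta)-Y(\eta',\eta')|^2\,.
$$
Clearly $\rE(Y)\leq C\|Y\|_2^2$. The letters $C,c$ denote positive constants which may depend on $k$ and change from line to line.

The diagonal of $Y$ defines a symmetric function $y$ on $\rV^k$. The Nash inequality of $\ZZ^{dk}$ gives $\|y\|_{\ell^2}^{2+4/(dk)}\leq C\rE(Y)\|y\|_{\ell^1}^{4/(dk)}$. For a density matrix $\rho$ we have $\|\rho^\od\|_2\leq1$, hence
\begin{equation}\label{E:nash}
\|\rho\|_2^{2+4/(dk)}\leq C\,\rE(\rho)\,.
\end{equation}
If $\bar y$ is obtained by averaging $y$ over the cubes of a partition of $\rV^k$ of mesh $\ell\geq1$, the Poincar\'e inequality gives
\begin{equation}\label{E:poinc}
\|y-\bar y\|_{\ell^2}^2\leq C\ell^2\,\rE(Y)\,.
\end{equation}

\smallskip
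We fix two constants $M$ and $R$. A \emph{local Hamiltonian} is a self-adjoint operator $K$ on $\hh$ with $\|K\|_\infty\leq M$ and $K(x,y)=0$ for $|x-y|>R$. A \emph{step} is a unitary operator of the form
$$
U=D\,V(1)\,,\qquad iV'(s)=K(s)V(s)\,,\quad V(0)=I\,,
$$
where $D$ is a diagonal unitary and $(K(s))_{0\leq s\leq 1}$ is a measurable family of local Hamiltonians. The operators $V(s)V(s')^*$ are then steps. So is $U^*$, which is associated to $D^*$ and $-DK(1-s)D^*$.

\begin{lemma}\label{L:step}
Let $U$ be a step. Then $|U(x,y)|\leq C_ae^{-a|x-y|}$ for every $a>0$. For all Hilbert-Schmidt operators $Y,Z$ on $\hh_k$,
\begin{equation}\label{E:sector}
\rE(Y^U)\leq C\rE(Y)\,,\qquad |\ps Z{Y^U-Y}|\leq C\,\rE(Y)^{1/2}\rE(Z)^{1/2}\,.
\end{equation}
In particular $\|Y^U-Y\|_2\leq C\rE(Y)^{1/2}$.
\end{lemma}
\begin{proof}
The first bound follows from the Dyson series. Let $K$ be a local Hamiltonian. The operator $K^{(k)}$ is bounded and only connects configurations at bounded distance. Treating $Y^\dg$ and $Y^\od$ separately, we get $\|[K^{(k)},Y]\|_2\leq C\rE(Y)^{1/2}$. As $[K^{(k)},Z^\dg]$ has zero diagonal,
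$$
\ps Z{[K^{(k)},Y]}=\ps{Z^\od}{[K^{(k)},Y]}+\ps{[K^{(k)},Z^\dg]}{Y^\od}\,,
$$
which is at most $C\rE(Y)^{1/2}\rE(Z)^{1/2}$ in modulus. Now $Y_s=Y^{V(s)}$ satisfies $iY_s'=[K(s)^{(k)},Y_s]$. Gronwall's lemma gives $\rE(Y_s)\leq C\rE(Y)$, and integration in $s$ gives \eqref{E:sector} for $V(1)$. Conjugation by $D$ preserves $\rE$ and changes only the off-diagonal part, so \eqref{E:sector} holds for $U$.
\end{proof}

\section{Noisy Quantum Random Walks}\label{S:model}

\subsection{General Setup}

There are two sources of randomness. The \emph{environment} $\omega$ lies in a probability space $(\Omega,\bP)$, equipped with an ergodic measure preserving action $(\tau_{n,z})$ of $\ZZ\times\ZZ^d$. The environment may be static, or even constant. The \emph{noise} is a family $\xi=(\xi_{n,z})$ of i.i.d.\ variables, independent of $\omega$, with law $\PP$. The symbol $\EE$ denotes the average over the noise only, and $\bE$ the average over $\omega$.

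\bigskip\noindent
(H1)\ \ \emph{Each $U_n$, $n\in\ZZ$, is a step whose data $D$, $K(\cdot)$ are measurable functions of $\omega$ and $(\xi_{n,z})_{z\in\ZZ^d}$, covariant under space-time translations. Changing one variable $\xi_{n,z}$ changes only those entries of $D$ and $K(s)$ whose indices are within distance $R$ of $z$.}

\bigskip
We put $U_{m,n}=U_{n-1}\cdots U_m$. The mean state of $k$ copies of the walk evolves by the completely positive maps
$$
\rM_n(Y)=\EE\left[Y^{U_n}\right],
$$
which depend on $\omega$. For $k=1$ this is an open quantum walk. Note that
\begin{equation}\label{E:var}
\|Y\|_2^2-\|\rM_n(Y)\|_2^2=\EE\,\|Y^{U_n}-\rM_n(Y)\|_2^2\,.
\end{equation}
The second hypothesis is a one-step ellipticity condition. It says that the noise is felt by the coherences and, through the hopping, by the gradients.

\bigskip\noindent
(H2)\ \ \emph{For each $k\geq1$ there is $c_k>0$ such that, for almost every $\omega$ and every self-adjoint Hilbert-Schmidt operator $Y$ on $\hh_k$,}
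$$
\|Y\|_2^2-\|\rM_0(Y)\|_2^2\geq c_k\,\rE(Y)\,.
$$

By stationarity the same then holds for all the $\rM_n$'s. We assume (H1) and (H2) throughout.

\begin{lemma}\label{L:rev}
The reversed family $\widehat U_n=U_{-n-1}^*$ also satisfies (H1) and (H2), with other constants. In particular $\|Y\|_2^2-\|\rM_n^*(Y)\|_2^2\geq c\,\rE(Y)$.
\end{lemma}
\begin{proof}
Hypothesis (H1) is clear from the description of the adjoint of a step. Put $U=U_n$, $Z=\rM_n^*(Y)$ and $\Delta=\|Y\|_2^2-\|Z\|_2^2$. Then
$$
\Delta=\EE\,\|Y^{U^*}-Z\|_2^2=\EE\,\|Y-Z^U\|_2^2\geq\EE\,\|\rM_n(Z)-Z^U\|_2^2\geq c_k\,\rE(Z)\,.
$$
Hence $\rE(Y)\leq 2\,\EE\,\rE(Z^U)+C\,\EE\|Y-Z^U\|_2^2\leq C\Delta$, by Lemma \ref{L:step}.
\end{proof}

\subsection{Examples}\label{SS:ex}

\noindent{\bf Coined walks with random phases.} A coined walk on $\ZZ^d$ can be described on the edges: a walker at the vertex $v$ is labelled by the edge through which it arrived. At time $j$ the \emph{active} vertices are those with the parity of $j$. Each of them mixes its $2d$ edges by a unitary coin $G_{j,v}$. We multiply the coins by i.i.d.\ phases, and put
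$$
W_j=\bigoplus_{v\ {\rm active}}e^{i\theta_{j,v}}\,G_{j,v}\,,\qquad U_n=W_{4n+4}W_{4n+3}W_{4n+2}W_{4n+1}\,.
$$
An edge is located at its even endpoint and the even sublattice is identified with $\ZZ^d$, so that $q=2d$. We assume that:
\begin{itemize}
\item the field $(G_{j,v})$ is stationary and ergodic under the group generated by the even translations and by $j\mapsto j+4$;
\item the entries of the coins have modulus at least some $\kappa>0$;
\item $|\EE\, e^{im\theta}|<1$ for all integers $m\neq0$.
\end{itemize}
For instance $\theta$ may be uniform on an arbitrarily small interval. The coins may all be the Hadamard matrix, or be static and i.i.d. When $\theta$ is uniform on the circle, the averaged dynamics is an inhomogeneous Open Quantum Random Walk in the sense of \cite{APSS}.

\bigskip\noindent{\bf The Anderson model with a fluctuating potential.} Let $q=1$, let $H$ be the adjacency matrix of $\ZZ^d$, and consider
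\begin{equation}\label{E:schr}
i\,\partial_t\psi_t(x)=H\psi_t(x)+\big(u(t,x)+\lambda\, v_x(t)\big)\,\psi_t(x)\,,\qquad\lambda\neq0\,.
\end{equation}
Here $u$ is any bounded real field, stationary and ergodic under $\ZZ\times\ZZ^d$. It may be a static i.i.d.\ or quasi-periodic potential of any strength. The $v_x$'s are independent of each other and of $u$. They are either white noises (in the Stratonovich sense), or copies of a stationary irreducible Markov chain on a finite subset of $\RR$ with at least two points. The latter case includes the flip model of \cite{KS}. The operator $U_n$ is the propagator from time $n$ to time $n+1$.

\bigskip
We check in Subsection \ref{SS:check} that all these walks satisfy (H1) and (H2).

\section{Diffusive Bounds}\label{S:bounds}

In this section $\omega$ and a starting time $s\in\ZZ$ are fixed, and the constants depend on neither. For a unit vector $\varphi$ we put $\psi_n=U_{s,s+n}\varphi$.

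\subsection{Decay and Confinement}

\begin{proposition}\label{P:nash}
Let $\rho$ be a density matrix on $\hh_k$ and put $\rho_n=\rM_{s+n-1}\cdots\rM_s(\rho)$. For $n\geq1$,
\begin{equation}\label{E:decay}
\|\rho_n\|_2^2+\sum_{j\geq n}\rE(\rho_j)\leq C\,n^{-dk/2}\,.
\end{equation}
Moreover, for every deterministic $\chi\in\hh$,
\begin{equation}\label{E:mom}
\EE\,|\ps\chi{\psi_n}|^{2k}\leq C\,n^{-dk/2}\,\|\chi\|^{2k}\,.
\end{equation}
\end{proposition}
\begin{proof}
Put $\alpha_n=\|\rho_n\|_2^2$. By (H2) and \eqref{E:nash},
$$
\alpha_n-\alpha_{n+1}\geq c_k\,\rE(\rho_n)\geq c\,\alpha_n^{1+2/(dk)}\,.
$$
Thus $\alpha_n^{-2/(dk)}$ increases by at least a constant at each step, which gives \eqref{E:decay}.

Let $\|\chi\|=1$ and $m=\lfloor n/2\rfloor$. The vectors $\psi_m$ and $\chi'=U_{s+m,s+n}^*\chi$ are independent. Hence the left hand side of \eqref{E:mom} is the scalar product of $\EE\,|\psi_m\rangle\langle\psi_m|^{\otimes k}$ and $\EE\,|\chi'\rangle\langle\chi'|^{\otimes k}$. We bound the norms of these two density matrices by \eqref{E:decay}, using Lemma \ref{L:rev} for the second.
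\end{proof}

\begin{proposition}\label{P:conf}
If $\varphi$ is supported in a set $A$ of diameter at most $L$, then
\begin{equation}\label{E:exp}
\EE\sum_xe^{\dist(x,A)/\sqrt n}\,|\psi_n(x)|^2\leq C\,(1+L/\sqrt n)^{d/2}\,.
\end{equation}
Let $\Gamma\subset\RR^d$ be compact and let $\Gamma^\ell$ be its closed $\ell$-neighborhood. For every unit vector $\varphi$,
\begin{equation}\label{E:leak}
\EE\big(\mu_N(\varphi)(\Gamma)-\mu_N(\psi_n)(\Gamma^\ell)\big)_+\leq C_\Gamma\,(1+N/\sqrt n)^{d/4}\,e^{-\ell N/(2\sqrt n)}\,.
\end{equation}
\end{proposition}
\begin{proof}
Let $h$ be the multiplication by $\dist(x,A)$, truncated at an arbitrary height. Put $\rho_n=\EE\,|\psi_n\rangle\langle\psi_n|$ and $\Phi(n,\theta)=\|e^{\theta h}\rho_ne^{\theta h}\|_2$. We first show that
\begin{equation}\label{E:davies}
\Phi(n+1,\theta)\leq(1+C\theta^2)\,\Phi(n,\theta)\,,\qquad0\leq\theta\leq1\,.
\end{equation}
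Put $Y=e^{\theta h}\rho_ne^{\theta h}$, $U=U_{s+n}$ and $B=h-UhU^*$. By Lemma \ref{L:step} and Schur's test, $\|B\|_\infty\leq C$ and $e^{\theta h}Ue^{-\theta h}=(I+\theta B)U+O(\theta^2)$ in operator norm. Therefore
$$
\Phi(n+1,\theta)^2=\|\EE\, Y^U\|_2^2+2\theta\,\EE\,\ps{\EE\, Y^U}{BY^U+Y^UB}+O(\theta^2\|Y\|_2^2)\,.
$$
Replacing $\EE\, Y^U$ by $Y^U$ in the scalar product costs $C\|Y\|_2\,\rE(Y)^{1/2}$, by Lemma \ref{L:step}. What remains is twice
$$
\tr\big(B\,(Y^U)^2\big)=\tr\big(h\,(Y^U)^2\big)-\tr(hY^2)=\int_0^1\tr\big(i[K(t),h]\,Y_t^2\big)\,dt\,,
$$
where $Y_t=Y^{V(t)}$. The operator $[K(t),h]$ is bounded and has zero diagonal. We may thus replace $Y_t^2$ by $Y_t^2-(Y_t^\dg)^2$, whose trace norm is at most $2\|Y_t\|_2\|Y_t^\od\|_2\leq C\|Y\|_2\,\rE(Y)^{1/2}$. With (H2) we get
$$
\Phi(n+1,\theta)^2\leq\|Y\|_2^2-c_1\rE(Y)+C\theta\|Y\|_2\,\rE(Y)^{1/2}+C\theta^2\|Y\|_2^2\,,
$$
and \eqref{E:davies} follows.

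By the Cauchy-Schwarz inequality, $\Phi(n,\theta/2)^2\leq \Phi(n,0)\,\Phi(n,\theta)$. Put $\beta_j=2^{jd/2}\,\Phi(4^j,2^{-j})$. As $\Phi(0,1)=1$ we have $\beta_0\leq C$. By \eqref{E:davies} and \eqref{E:decay},
$$
\beta_{j+1}\leq C\,2^{jd/2}\,\Phi(4^j,2^{-j-1})\leq C\,\beta_j^{1/2}\,.
$$
So $(\beta_j)$ is bounded, and \eqref{E:davies} gives $\Phi(n,n^{-1/2})\leq Cn^{-d/4}$ for all $n$. We now remove the truncation. The left hand side of \eqref{E:exp} is at most
$$
\Phi(n,n^{-1/2})\,\Big(\sum_xe^{-2\dist(x,A)/\sqrt n}\Big)^{1/2}\leq Cn^{-d/4}(L+\sqrt n)^{d/2}\,.
$$

For \eqref{E:leak}, let $\psi'$ be the evolution at time $n$ of the restriction of $\varphi$ to $N\Gamma$, and let $\Pi$ be the projection on $N\Gamma^\ell$. By unitarity,
$$
\|\psi'\|^2=\ps{\psi'}{\psi_n}\leq\tfrac12\|\psi'\|^2+\tfrac12\|\Pi\psi_n\|^2+\|(I-\Pi)\psi'\|\,.
$$
The difference in \eqref{E:leak} is thus at most $2\|(I-\Pi)\psi'\|$, which is controlled by \eqref{E:exp}.
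\end{proof}

\subsection{Concentration}

Let $\rF_m$ be generated by the noise of the first $m$ steps after time $s$.

\begin{proposition}\label{P:conc}
Let $F$ be a self-adjoint Hilbert-Schmidt operator on $\hh$. For $1\leq m\leq n$ and every integer $p\geq2$,
$$
\big\|\ps{\psi_n}{F\psi_n}-\EE\big[\ps{\psi_n}{F\psi_n}\,\big|\,\rF_m\big]\big\|_{L^p(\PP)}\leq C_p\,m^{-d/2}\,\|F\|_2\,.
$$
\end{proposition}
\begin{proof}
Put $F_n=F$ and $F_j=\rM_{s+j}^*(F_{j+1})$. Then $\ps{\psi_j}{F_j\psi_j}$ is a martingale, and Lemma \ref{L:rev} gives
\begin{equation}\label{E:back}
\sum_{j=m}^{n-1}\rE(F_{j+1})\leq C\|F\|_2^2\,.
\end{equation}
We split the increment from $j$ to $j+1$ into martingale increments $\Delta_{j,z}$, by revealing the variables $\xi_{s+j,z}$ one at a time. By the Burkholder and Minkowski inequalities, the square of the norm to be estimated is at most $C_p\sum_{j,z}\|\Delta_{j,z}\|_{L^p}^2$.

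Fix $j$ and $z$. Put $\psi=\psi_{j+1}$ and let $\psi'$ be the vector obtained when $\xi_{s+j,z}$ is replaced by an independent copy. Put $G=F_{j+1}-F_{j+1}(x_z,x_z)I$, where $x_z=(z,1)$. As $\psi$ and $\psi'$ are unit vectors, $\Delta_{j,z}$ is a conditional expectation of
$$
\ps\psi{G\psi}-\ps{\psi'}{G\psi'}=\ps{\psi-\psi'}{G\psi}+\ps{G\psi'}{\psi-\psi'}\,.
$$
Let $U,U'$ be the two versions of the step, so that $\psi'=U'U^*\psi$. Duhamel's formula, (H1) and Lemma \ref{L:step} give
$$
|(U'U^*-I)(y,x)|\leq Ce^{-|y-z|-|x-z|}\,.
$$
By \eqref{E:mom}, the $L^{2p}$ norm of $(\psi-\psi')(y)$ is then at most $Cm^{-d/4}e^{-|y-z|}$. Again by \eqref{E:mom}, the $L^{2p}$ norms of $(G\psi)(y)=\ps{G\delta_y}\psi$ and of $(G\psi')(y)$ are at most $Cm^{-d/4}\|G\delta_y\|$. Hence
$$
\|\Delta_{j,z}\|_{L^p}^2\leq Cm^{-d}\sum_ye^{-|y-z|}\Big(\|F_{j+1}^\od\delta_y\|^2+|F_{j+1}(y,y)-F_{j+1}(x_z,x_z)|^2\Big)\,.
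$$
The sum over $z$ is at most $Cm^{-d}\rE(F_{j+1})$, and \eqref{E:back} concludes.
\end{proof}

\section{The Central Limit Theorem}\label{S:CLT}

\subsection{The Poisson Equation}

A random matrix $a(\omega)$ indexed by $\rV$ is \emph{covariant} if $a(\omega)(x+z,y+z)=a(\tau_{0,z}\omega)(x,y)$. With $\rV_0=\{0\}\times\{1,\ldots,q\}$, we put
$$
\rT(a)=\frac1q\,\bE\sum_{x\in\rV_0}a(x,x)\,,\qquad\|a\|^2=\frac1q\,\bE\sum_{x\in\rV_0}\sum_{y\in\rV}|a(x,y)|^2\,.
$$
If $a$ also depends on the noise, we average over the noise too. This is the usual trace per unit volume. It is cyclic, and bounded covariant operators act boundedly for $\|\cdot\|$ by left and right multiplication.

Let $\rS$ be the real Hilbert space of Hermitian covariant matrices $a(\omega)$ with $\|a\|<\infty$. The time shift $(Ta)(\omega)=a(\tau_{1,0}\omega)$ is an isometry of $\rS$. We put
$$
\nabla a=\big(a^\od,\ (a(x,x)-a(y,y))_{x\sim y}\big)\,,
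$$
and we measure $\nabla a$ with the same norm per unit volume. The adjoint $\nabla^*$ is given by the same local formula as for the Hilbert-Schmidt product: an off-diagonal matrix, plus a discrete divergence on the diagonal.

Lemmas \ref{L:step} and \ref{L:rev} remain true in $\rS$, with $\|a\|$ and $\|\nabla a\|^2$ in place of $\|Y\|_2$ and $\rE(Y)$. Indeed, if $a$ is bounded and of finite range, we apply them to its restriction to a large box, take expectations and divide by the volume. The boundary terms vanish in the limit by the exponential decay of $U(x,y)$. Such matrices are dense in $\rS$.

Put $U=U_0$ and
$$
B_i=U^*X_iU-X_i=\int_0^1V(s)^*\,i[K(s),X_i]\,V(s)\,ds\,,\qquad b_i=\EE\,B_i\,.
$$
These operators are bounded and covariant. Since $[K(s),X_i]$ has zero diagonal, we have for all $a\in\rS$
\begin{equation}\label{E:b}
|\rT(a\,b_i)|\leq C\sup_s\|(V(s)aV(s)^*)^\od\|\leq C\|\nabla a\|\,.
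\end{equation}

\begin{lemma}\label{L:poisson}
For every $\delta\in(0,1]$ and $i=1,\ldots,d$ there exist $a_i\in\rS$ and a covariant field $w_i$ such that
\begin{equation}\label{E:poisson}
\boxed{\ \ \rM_0^*(X_i+Ta_i)-(X_i+a_i)=\nabla^*w_i\,,\qquad\|w_i\|\leq\delta\ \ }
\end{equation}
and $\|\nabla a_i\|\leq C$, with $C$ independent of $\delta$.
\end{lemma}
\begin{proof}
We drop the index $i$. As $\rM_0^*T$ is a contraction, for $\gamma>0$ there is $a_\gamma\in\rS$ with
$$
(1+\gamma)a_\gamma-\rM_0^*(Ta_\gamma)=b\,.
$$
For this choice the left hand side of \eqref{E:poisson} is $\gamma a_\gamma$. We take the scalar product of the equation with $a_\gamma$. Using $2\rT(a(a-y))\geq\|a\|^2-\|y\|^2$, Lemma \ref{L:rev} and \eqref{E:b}, we find
$$
\gamma\|a_\gamma\|^2+c\|\nabla a_\gamma\|^2\leq C\|\nabla a_\gamma\|\,.
$$
Thus $\|\nabla a_\gamma\|\leq C$, and $\gamma a_\gamma\to0$ in $\rS$ as $\gamma\to0$.

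Put $e=(1+\gamma-T)a_\gamma=b+(\rM_0^*-I)(Ta_\gamma)$. By \eqref{E:b} and \eqref{E:sector}, $|\rT(e\,y)|\leq C\|\nabla y\|$ for all $y\in\rS$. The same bound holds for $T^je$. It therefore holds for
$$
\gamma a_\gamma=\sum_{j\geq0}\gamma(1+\gamma)^{-j-1}\,T^je\,,
$$
which is a convex combination. By Riesz' theorem $\gamma a_\gamma=\nabla^*w_\gamma$, where $\|w_\gamma\|\leq C$ and $w_\gamma$ lies in the closure of the range of $\nabla$. As $\gamma a_\gamma\to0$, the fields $w_\gamma$ tend weakly to 0. By Mazur's lemma some convex combination of them has norm at most $\delta$. The same combination of the $a_\gamma$'s has the required properties.
\end{proof}

For $l\in\RR^d$ put $a_l=\sum_il_ia_i$, and define $B_l$, $b_l$, $w_l$ in the same way. We have
$$
B_l+U^*(Ta_l)U-a_l=(B_l-b_l)+\big(U^*(Ta_l)U-\rM_0^*(Ta_l)\big)+\nabla^*w_l\,,
$$
and the norm of the right hand side is at most $C|l|$, uniformly in $\delta$. Along some sequence $\delta\to0$, which we now fix, the formula
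\begin{equation}\label{E:cov}
\boxed{\ \ l\cdot\Sigma\, l=\lim_{\delta\to0}\big\|U^*(l\cdot X+Ta_l)\,U-(l\cdot X+a_l)\big\|^2\ \ }
\end{equation}
therefore defines a deterministic non-negative matrix $\Sigma$. The next theorem shows that $\Sigma$ does not depend on the choices made.

\subsection{The Averaged Walk}

We first treat the open walk in a fixed environment. It will be essential that the exceptional set does not depend on the initial states.

\begin{theorem}\label{T:av}
The matrix $\Sigma$ is positive definite, and there is a set $\Omega_0$ of full measure with the following property. Let $\omega\in\Omega_0$. Let $s_N,n_N$ be integers with $s_N=O(N^2)$ and $n_N/N^2\to t>0$. Let $\varphi_N$ be unit vectors such that $\mu_N(\varphi_N)$ converges weakly to a probability measure $\mu$. Then
$$
\EE\,\mu_N(U_{s_N,s_N+n_N}\,\varphi_N)\ \longrightarrow\ \mu*\rN(0,t\Sigma)\,.
$$
\end{theorem}
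\begin{proof}
We use the pointwise ergodic theorem for increasing sequences of boxes (\cite{Kre}, Chapter 6). It implies that, for $\alpha\in L^1(\bP)$ and almost every $\omega$,
\begin{equation}\label{E:erg}
N^{-d-2}\sum_{n,z}f(n/N^2,z/N)\,\alpha(\tau_{n,z}\omega)\longrightarrow\bE[\alpha]\int f
\end{equation}
for every compactly supported Riemann integrable $f$. Only countably many functions $\alpha$ occur below, all built from the solutions of \eqref{E:poisson}. We take for $\Omega_0$ the set where \eqref{E:erg} holds for them, and where (H2), \eqref{E:poisson} and their time shifts hold. Passing to a subsequence, we may assume that $s_N/N^2$ converges.

Let $\rho_n$ be the mean state $n$ steps after time $s_N$. Let $\mu_t^N$ be the law of $X/N$ in the state $\rho_{\lfloor tN^2\rfloor}$. For fixed $t_0>0$, \eqref{E:decay} gives
\begin{equation}\label{E:apriori}
\sup_{n\geq t_0N^2}\|\rho_n\|_2^2+\sum_{n\geq t_0N^2}\rE(\rho_n)\leq CN^{-d}\,.
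\end{equation}

\smallskip
\emph{First step: compactness.} For $f\in C_c^\infty(\RR^d)$ we have $\rE(f(X/N))\leq CN^{d-2}$. By \eqref{E:sector} and \eqref{E:apriori}, for $n\geq m\geq t_0N^2$,
$$
|\tr((\rho_n-\rho_m)f(X/N))|\leq C\sqrt{n-m}\,/N\,.
$$
The measures $\mu_t^N$ are tight, by \eqref{E:leak} with $\Gamma$ and $\ell$ large. Along a subsequence, $\mu_t^N$ thus converges to a continuous family of probability measures $\mu_t$, locally uniformly in $t>0$. By \eqref{E:apriori} each $\mu_t$ has a density in $L^2$. For the same reason the mass of any cube converges, locally uniformly in $t$, to a continuous function of $t$.

Furthermore \eqref{E:leak} gives $\liminf_{t\to0}\mu_t(\Gamma^\ell)\geq\mu({\rm int}\,\Gamma)$ for all $\Gamma$ and $\ell>0$. Hence $\mu_t\to\mu$ as $t\to0$.

\smallskip
\emph{Second step: the corrected test function.} Fix $\delta$ and a function $f$ in $C_c^\infty((0,\infty)\times\RR^d)$. We write $f_n=f(n/N^2,X/N)$, and similarly for the derivatives of $f$. For a covariant field $a$ we write $a_n=T^{s_N+n}a$. Repeated indices $i,j$ are summed. Put
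$$
F_n=f_n+N^{-1}(\partial_if)_n\,a_{i,n}\,.
$$
These operators are Hilbert-Schmidt, and by telescoping
\begin{equation}\label{E:tele}
\sum_n\tr\big(\rho_n\,(\rM_{s_N+n}^*(F_{n+1})-F_n)\big)=0\,.
\end{equation}
For $h\in C_c^\infty(\RR^d)$, expanding $h(y/N)$ around $x/N$ in the kernel of $U^*h(X/N)$ gives
$$
U^*h=h\,U^*+N^{-1}(\partial_ih)\,B_iU^*+\tfrac12N^{-2}(\partial_i\partial_jh)\,[[U^*,X_i],X_j]+\cdots
$$
The remainder of order $p$ has a kernel bounded by $CN^{-p}|x-y|^p|U^*(x,y)|$, which vanishes unless $x$ or $y$ is $O(N)$. By Schur's test it is of the form $N^{-p}A\,e^{-|X|/N}$, with $\|A\|_\infty\leq C$. We use $p=3$ for $f$ and $p=2$ for $\partial_if$. With \eqref{E:poisson} we obtain
\begin{multline}\label{E:expand}
\rM_{s_N+n}^*(F_{n+1})-F_n=N^{-1}(\partial_if)_n\,\nabla^*w_{i,n}\\
+N^{-2}\big((\partial_tf)_n+(\partial_i\partial_jf)_n\,c_{ij,n}\big)+R_n\,,
\end{multline}
where
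\begin{gather*}
c_{ij}=\EE\left[\tfrac12[[U^*,X_i],X_j]\,U+B_j\,U^*(Ta_i)U\right],\\
\|R_n\|_2\leq CN^{-3}\Big(N^{d/2}+\sum_i\|e^{-|X|/N}a_{i,n+1}\|_2\Big)\,.
\end{gather*}
The matrices $c_{ij}$ are covariant, with finite norm.

\smallskip
\emph{Third step: passing to the limit.} We insert \eqref{E:expand} in \eqref{E:tele}. The sums run over $O(N^2)$ values of $n$, all larger than some $t_0N^2$.

By the ergodic theorem, the sum of the squared norms of the rows of $T^na_i$ over $|n|\leq L^2$, $|x|\leq L$ is $O(L^{d+2})$. Summing over shells of width $N$ gives $\sum_n\|e^{-|X|/N}a_{i,n+1}\|_2^2=O(N^{d+2})$. With \eqref{E:apriori}, the terms $R_n$ contribute $O(1/N)$.

Next we have
$$
\tr\big(\rho_n(\partial_if)_n\nabla^*w_{i,n}\big)=\ps{\nabla((\partial_if)_n\,\rho_n)}{w_{i,n}}\,,
$$
which only involves the rows of $w_{i,n}$ with $|x|=O(N)$. Also $\rE((\partial_if)_n\rho_n)\leq C\rE(\rho_n)+CN^{-2}\|\rho_n\|_2^2$. By \eqref{E:apriori} and \eqref{E:erg}, the first term of \eqref{E:expand} contributes, in the limit, at most
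$$
C_f\,N^{-1}\cdot N^{-d/2}\cdot\delta N^{(d+2)/2}=C_f\,\delta\,,
$$
with $C_f$ independent of $\delta$.

In the term containing $c_{ij}$, the same estimates show that $\rho_n^\od$ contributes $O(1/N)$. By \eqref{E:poinc}, replacing the diagonal of $\rho_n$ by its averages over cubes of side $\e N$ costs $O(\e)$. The masses of these cubes converge uniformly in time, by the first step. Hence \eqref{E:erg} allows us to replace $c_{ij,n}(x,x)$ by $\rT(c_{ij})$. Letting $N\to\infty$ and then $\e\to0$, we get
\begin{equation}\label{E:weak}
\Big|\int_0^\infty\mu_t\big(\partial_tf+\rT(c_{ij})\,\partial_i\partial_jf\big)\,dt\Big|\leq C_f\,\delta\,.
\end{equation}

\smallskip
\emph{Fourth step: the covariance.} We have $[[U^*,l\cdot X],l\cdot X]\,U=B_l^2+[B_l,l\cdot X]$, and the last commutator has zero diagonal. Hence
$$
2\,l_il_j\rT(c_{ij})=\|B_l\|^2+2\,\rT(B_l\,U^*(Ta_l)U)=\|B_l+U^*(Ta_l)U\|^2-\|a_l\|^2\,.
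$$
By \eqref{E:poisson} the noise average of $B_l+U^*(Ta_l)U$ is $a_l+\nabla^*w_l$. This gives
$$
2\,l_il_j\rT(c_{ij})=\|B_l+U^*(Ta_l)U-a_l\|^2+2\,\rT(a_l\,\nabla^*w_l)\,.
$$
The last term is $O(\delta)$, because $\|\nabla a_l\|\leq C|l|$. Letting $\delta\to0$ in \eqref{E:weak}, we find that $\partial_t\mu_t=\frac12\Sigma_{ij}\,\partial_i\partial_j\mu_t$ in the sense of distributions. Taking Fourier transforms gives $\mu_t=\mu*\rN(0,t\Sigma)$, whatever the subsequence. Finally, for $\mu=\delta_0$ the measure $\rN(0,t\Sigma)$ has a density by the first step, so $\Sigma$ is positive definite.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{T:main}
Assume (H1) and (H2), and let $\Sigma$ be the positive definite matrix given by \eqref{E:cov}.

\smallskip\noindent
1) For almost every environment and almost every realization of the noise, the following holds for every unit vector $\varphi\in\hh$. If $\psi_n=U_{0,n}\varphi$, then
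$$
\lim_{n\to\infty}\sum_{x\in\rV}f\Big(\frac x{\sqrt n}\Big)\,|\psi_n(x)|^2=\int_{\RR^d}f(u)\,g_\Sigma(u)\,du
$$
for all bounded continuous $f$. If $\varphi$ has finite support, this holds for all continuous $f$ of polynomial growth. In particular $\frac1n\sum_x|x|^2|\psi_n(x)|^2\to\tr\Sigma$.

\smallskip\noindent
2) For $\omega\in\Omega_0$ and any sequences as in Theorem \ref{T:av}, we have $\PP$-almost surely
$$
\mu_N(U_{s_N,s_N+n_N}\,\varphi_N)\longrightarrow\mu*\rN(0,t\Sigma)\,.
$$
\end{theorem}
\begin{proof}
We begin with 2). Put $\psi_j=U_{s_N,s_N+j}\varphi_N$, $n=n_N$ and $m=\lceil N^{3/2}\rceil$.

At time $m$ the right hand side of \eqref{E:leak} is summable in $N$. We apply the Borel-Cantelli lemma, with $\ell$ rational and $\Gamma$ a finite union of rational boxes. It shows that $\mu_N(\psi_m)\to\mu$ almost surely. On this event Theorem \ref{T:av} applies to the initial states $\psi_m$ and the starting times $s_N+m$. Therefore
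$$
\EE[\mu_N(\psi_n)\,|\,\rF_m]\longrightarrow\mu*\rN(0,t\Sigma)\qquad\mbox{almost surely.}
$$
Let $f$ be continuous with compact support. Then $\|f(X/N)\|_2\leq CN^{d/2}$, and Proposition \ref{P:conc} gives
$$
\big\|\mu_N(\psi_n)(f)-\EE[\mu_N(\psi_n)(f)\,|\,\rF_m]\big\|_{L^p}\leq C_pN^{-3d/4}N^{d/2}=C_pN^{-d/4}\,.
$$
For $p$ large the $p$-th powers are summable, so the difference tends to 0 almost surely. A countable dense set of functions $f$ gives 2).

\smallskip
We now take $s_N=0$, $N=\sqrt n$ and a fixed $\varphi$, so that $\mu=\delta_0$. This proves the weak convergence in 1) for a countable dense set of unit vectors. As $U_{0,n}$ is unitary, it extends to all unit vectors on the same event.

For $f$ of polynomial growth it suffices to prove that, for $\varphi=\delta_x$ and every integer $b$, the sequence $\ps{\psi_n}{|X/N|^b\psi_n}$ is almost surely bounded. The triangle inequality then gives the same bound for finitely supported $\varphi$, hence uniform integrability.

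Let $F$ be the restriction of $|X/N|^b$ to $\{|x|\leq N^{1+\e}\}$. By \eqref{E:exp} the discarded part has summable expectation. For $\e$ small we have $\|F\|_2\leq CN^{5d/8}$. So Proposition \ref{P:conc} again allows us to replace $\ps{\psi_n}{F\psi_n}$ by its conditional expectation given $\rF_m$. We split $\psi_m$ into its restrictions to $\{|x|\leq N\}$ and to $\{|x|>N\}$. The first has a bounded contribution, by \eqref{E:exp} applied between the times $m$ and $n$. The squared norm of the second has expectation at most $Ce^{-cN^{1/4}}$, by \eqref{E:exp} at time $m$, while $\|F\|_\infty\leq N^{b\e}$. Its contribution thus tends to 0 almost surely.
\end{proof}

\subsection{Examples}\label{SS:check}

\begin{proposition}
The walks of Subsection \ref{SS:ex} satisfy (H1) and (H2).
\end{proposition}
\begin{proof}
We fix $k$ and $Y$, and we denote by $\Delta$ the quantity \eqref{E:var} for $n=0$. For an operator $K$ on $\hh$ we abbreviate $[K^{(k)},Y]$ to $[K,Y]$. Note that
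\begin{equation}\label{E:offd}
\sum_x\|[E_{xx},Y]\|_2^2\geq\|Y^\od\|_2^2\,.
\end{equation}

\smallskip
\emph{Coined walks.} Each $W_j$ is generated by a block-diagonal Hamiltonian of norm at most $\pi$, and each phase affects one block. This gives (H1).

Consider sums over the pairs of edges $(a,b)$ sharing a vertex, including $a=b$. The sum of the $\|[E_{ab},Y^\od]\|_2^2$ is at most $C\|Y^\od\|_2^2$. The sum of the $\|[E_{ab},Y^\dg]\|_2^2$ is at least $c\,\rE(Y^\dg)$, since these pairs form a connected periodic graph. With \eqref{E:offd} we get
\begin{equation}\label{E:units}
\rE(Y)\leq C\sum_{(a,b)}\|[E_{ab},Y]\|_2^2\,.
\end{equation}

Let $Y_j$ be the image of $Y$ after $W_1,\ldots,W_j$. Let $(K_v)$ be a possibly random family of uniformly bounded operators, with $K_v$ supported within bounded distance of $v$. We say that it is \emph{controlled at time $j$} if
$$
\EE\sum_v\|[K_v,Y_j]\|_2^2\leq C\Delta\,.
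$$
This property is stable under linear combinations with bounded coefficients. By the Jacobi identity it is also stable under commutators.

Let $P_v$ be the projection on the edges at $v$, and $\eta(v)$ the number of points of $\eta$ on these edges. The phases of $W_j$ multiply the entry $(\eta,\eta')$ by $\exp\big(i\sum_v\theta_{j,v}(\eta(v)-\eta'(v))\big)$, where $v$ runs over the active vertices. By the assumption on $\theta$, the variance of this factor is at least $c\sum_v(\eta(v)-\eta'(v))^2$. Now $\Delta$ dominates the mean variance conditional on the phases of the other layers. Hence, for $1\leq j\leq4$, the family of the $P_v$ with $v$ active at time $j$ is controlled at the times $j-1$ and $j$.

Let $j\in\{2,3\}$. At time $j-1$ we thus control all the $P_v$, and also $W_j^*P_wW_j$ for $w$ not active at time $j$. Let $v$ be active, and let $a=\{v,v-e\}$ and $b=\{v,w\}$ be distinct edges. The vertices $v-e$ and $v+e$ have $v$ as their only common neighbor, so
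$$
K:=[P_{v-e},W_j^*P_{v+e}W_j]=[E_{aa},|\zeta\rangle\langle\zeta|]\,,\qquad\zeta=G_{j,v}^*\,\delta_{\{v,v+e\}}\,.
$$
We compute
$$
K':=[K,P_w]=\zeta_a\bar\zeta_bE_{ab}+\bar\zeta_a\zeta_bE_{ba}\,,\qquad K'+[P_{v-e},K']=2\zeta_a\bar\zeta_b\,E_{ab}\,.
$$
As $|\zeta_a\zeta_b|\geq\kappa^2$, the operators $E_{ab}$ are controlled. So are the $E_{aa}$, by means of $[E_{ab},E_{ba}]$ and $P_v$. The full matrix algebras of the active blocks are therefore controlled at time $j-1$. They are also controlled at time $j$, since conjugation by $W_j$ preserves them. At time 2 this covers both parities, and \eqref{E:units} gives $\EE\,\rE(Y_2)\leq C\Delta$. Finally $\rE(Y)\leq C\rE(Y_2)$ by Lemma \ref{L:step}.

\smallskip
\emph{A preliminary for Equation \eqref{E:schr}.} As in \cite{KS}, we use that the hopping turns gradients into coherences. Suppose that
$$
Y_t'=-i[H,Y_t]+\mathcal G_t(Y_t^\od)\,,
$$
where the linear maps $\mathcal G_t$ are uniformly bounded for $\|\cdot\|_2$. Then $\|Y_t'\|_2\leq C\rE(Y_t)^{1/2}$, so the energies $\rE(Y_t)$, $0\leq t\leq1$, are all comparable. Moreover
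$$
Y_{t+r}^\od-Y_t^\od=-ir[H,Y_t^\dg]+O\big(r\|Y_t^\od\|_2+r^2\rE(Y_t)^{1/2}\big)\,,
$$
and $\|[H,Y_t^\dg]\|_2^2\geq c\,\rE(Y_t^\dg)$. Fixing $r\leq1/4$ small enough, we obtain
\begin{equation}\label{E:hypo}
\rE(Y_0)\leq C\big(\|Y_t^\od\|_2^2+\|Y_{t+r}^\od\|_2^2\big)\,,\qquad0\leq t\leq1/2\,.
\end{equation}

\smallskip
\emph{White noise.} Let $\Theta(s)$ be the diagonal operator with entries $\lambda\int_n^{n+s}v_x$. Then (H1) holds with $K(s)=e^{i\Theta(s)}(H+u(n+s,\cdot))e^{-i\Theta(s)}$ and $D=e^{-i\Theta(1)}$. By It\^o's formula the averaged evolution is
$$
Y_t'=-i[H+u,Y_t]-\frac{\lambda^2}2\sum_x[E_{xx},[E_{xx},Y_t]]\,.
$$
By \eqref{E:offd} we get $\Delta\geq\lambda^2\int_0^1\|Y_t^\od\|_2^2\,dt$, and \eqref{E:hypo} gives (H2).

\smallskip
\emph{Markov noise.} We include the values $v_x(n)$ at integer times in the environment. This field is mixing and independent of $u$, so the enlarged environment is ergodic. Given these values, the pieces of the paths $v_x$ on the intervals $[n,n+1]$ are independent bridges, which we sample with the $\xi_{n,x}$. This gives (H1), with $D=I$.

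Let $Y_t$ be the random unitary evolution of $Y$. Take $t\in\{0,r\}$ and $\e\leq1/4$. We resample all the paths on $(t,t+\e)$, conditionally on their values outside this interval, and denote the new objects by $\tilde v$ and $\tilde Y$. As the later evolution is unitary and unchanged, $\EE\|Y_{t+\e}-\tilde Y_{t+\e}\|_2^2\leq2\Delta$. On the other hand,
$$
Y_{t+\e}-\tilde Y_{t+\e}=-i\lambda\sum_x\vartheta_x\,[E_{xx},Y_t]+O\big(\e^2\rE(Y)^{1/2}\big)\,,\qquad\vartheta_x=\int_t^{t+\e}(v_x-\tilde v_x)\,.
$$
Given the paths up to time $t$, the $\vartheta_x$ are independent and centered. Their variance is at least $c\,\e^3$. Indeed, with probability at least $c\,\e$, each of $v_x$ and $\tilde v_x$ makes a single jump in the interval, the former in its first third and the latter in its last third. The conditioning on $v_x(1)$ changes these probabilities by bounded factors only. With \eqref{E:offd} we get
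$$
\EE\,\|Y_t^\od\|_2^2\leq C\e^{-3}\Delta+C\e\,\rE(Y)\,.
$$
We insert this in \eqref{E:hypo} and choose $\e$ small. This proves (H2).
\end{proof}

Let us compute $\Sigma$ in the simplest case, Equation \eqref{E:schr} with $u=0$ and white noise. The operator $i[H,X_j]$ is off-diagonal and commutes with $H$. Hence $a_j=\lambda^{-2}\,i[H,X_j]$ solves \eqref{E:poisson} with $w_j=0$. It\^o's isometry turns \eqref{E:cov} into $l\cdot\Sigma\,l=2\lambda^2\|a_l\|^2$, that is,
$$
\Sigma=\frac4{\lambda^2}\,I\,.
$$
This is the classical diffusion matrix of the averaged dynamics. By Theorem \ref{T:main} it also governs almost every individual wave packet.

\section{Application to Quantum Measurement Records}\label{S:rec}

Suppose that, for $k=1$, each $\rM_n$ takes its values in the states of the form $\sum_z\rho_z\otimes|z\rangle\langle z|$. This happens when each step ends with independent uniform phases on the sites. The averaged dynamics is then an Open Quantum Random Walk in a random environment, possibly with several Kraus operators for each jump.

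As in \cite{AGS}, we consider its quantum trajectory. We start from a state located at the origin and measure the position after each application of $\rM_n$. Let $S_n\in\ZZ^d$ be the $n$-th recorded position.

\begin{theorem}
For almost every environment, the process $(S_{\lfloor nt\rfloor}/\sqrt n)_{t\geq0}$ converges in law to a Brownian motion with covariance matrix $\Sigma$.
\end{theorem}
\begin{proof}
On average, a position measurement does not change a state of the above form. Hence, given the record up to time $m$, the law of $S_n$ is that of the averaged walk started at time $m$ from a state located at $S_m$. By \eqref{E:exp} the fourth moment of $S_n-S_m$ is at most $C(n-m)^2$. This gives tightness, with continuous limit paths.

Let $m=\lfloor sN^2\rfloor$ and $n=\lfloor tN^2\rfloor$, with $s<t$. Theorem \ref{T:av} holds along every sequence of initial states whose rescaled location converges. So the conditional law of $(S_n-S_m)/N$ converges to $\rN(0,(t-s)\Sigma)$, uniformly in the internal state and for $S_m/N$ in compact sets. This identifies the finite-dimensional limits.
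\end{proof}

For classical doubly stochastic walks, results of this kind can be found in \cite{DK}.

\section{The Gaussian Limit of the Amplitudes}\label{S:amp}

Theorem \ref{T:main} describes $|\psi_n|^2$ after summation over many sites. We now show that individual amplitudes keep fluctuating, with a universal law.

\begin{theorem}\label{T:amp}
Assume (H1) and (H2). For almost every environment the following properties hold under $\PP$.

\smallskip\noindent
1) Let $\varphi_n,\chi_n$ be unit vectors such that $\mu_{\sqrt n}(\varphi_n)$ and $\mu_{\sqrt n}(\chi_n)$ converge to probability measures $\mu$ and $\nu$. Then for every $k\geq1$,
$$
\lim_{n\to\infty}n^{dk/2}\,\EE\,|\ps{\chi_n}{U_{0,n}\varphi_n}|^{2k}=k!\,\Big(\frac1q\iint g_\Sigma(v-u)\,\mu(du)\,\nu(dv)\Big)^k\,.
$$

\noindent
2) Let $\varphi$ be a unit vector, $\psi_n=U_{0,n}\varphi$, and let $z_n\in\ZZ^d$ satisfy $z_n/\sqrt n\to v$. Let $e^{i\theta}$ be an independent uniform phase. Then
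$$
\big(n^{d/4}e^{i\theta}\,\psi_n(z_n+x)\big)_{x\in\rV}
$$
converges, in the sense of finite-dimensional distributions, to a family of independent circular complex Gaussian variables with variance $g_\Sigma(v)/q$.
\end{theorem}
\begin{proof}
By Lemma \ref{L:rev}, Theorem \ref{T:main} applies to the reversed walk, with some covariance $\widehat\Sigma$. We take $\omega$ in the good sets of both walks and put $N=\sqrt n$.

For $0<m<n$ consider the independent vectors $\psi=U_{0,m}\varphi_n$ and $\chi=U_{m,n}^*\chi_n$. Put $\rho=\EE\,|\psi\rangle\langle\psi|^{\otimes k}$ and $\sigma=\EE\,|\chi\rangle\langle\chi|^{\otimes k}$. The moment to be computed is $\tr(\rho\,\sigma)$, whatever $m$. Fix an interval $J=[s_0,s_1]$ with $0<s_0<s_1<1$. By \eqref{E:decay} we can choose $m\in nJ$, independently of $\chi_n$, such that
$$
\rE(\rho)\leq CN^{-dk-2}\,,\qquad\|\rho\|_2^2+\|\sigma\|_2^2\leq CN^{-dk}\,.
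$$
Along a subsequence $m/n\to s\in J$.

The off-diagonal parts contribute $O(N^{-dk-1})$ to $\tr(\rho\,\sigma)$. Let $y$ be the function on $\rV^k$ given by the diagonal of $\rho$. If $\pi(\mathbf x)$ is the number of distinct reorderings of $\mathbf x=(x_1,\ldots,x_k)$, then
$$
y(\mathbf x)=\pi(\mathbf x)\,\EE\prod_i|\psi(x_i)|^2\,,\qquad\tr(\rho^\dg\sigma^\dg)=\sum_{\mathbf x\in\rV^k}y(\mathbf x)\,\EE\prod_i|\chi(x_i)|^2\,.
$$
We partition $\RR^d$ into cubes of side $\e$. In the last sum we replace $y$ by its averages over the sets $N\Lambda_1\times\cdots\times N\Lambda_k$, where the $\Lambda_i$'s are cubes of the partition. By \eqref{E:poinc} the error is $O(\e N^{-dk})$.

Such a set has $(q\e^dN^d)^k(1+o(1))$ points. We have $\pi=k!$ at all but $O(N^{d(k-1)})$ of them. By the Cauchy-Schwarz inequality, the sum of $y$ over the exceptional points is $O(N^{-d/2})$. Consequently
\begin{multline*}
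N^{dk}\tr(\rho\,\sigma)=\frac{k!}{(q\e^d)^k}\sum_{\Lambda_1,\ldots,\Lambda_k}\EE\Big[\prod_i\mu_N(\psi)(\Lambda_i)\Big]\,\EE\Big[\prod_i\mu_N(\chi)(\Lambda_i)\Big]\\
+O(\e)+o(1)\,.
\end{multline*}
By part 2) of Theorem \ref{T:main}, the random measures $\mu_N(\psi)$ and $\mu_N(\chi)$ converge almost surely to the deterministic probability measures with densities $\mu*g_{s\Sigma}$ and $\nu*g_{(1-s)\widehat\Sigma}$. The expectations therefore factorize in the limit, and tightness allows us to sum over the cubes. Letting $\e\to0$ we obtain
\begin{equation}\label{E:lim}
N^{dk}\tr(\rho\,\sigma)\longrightarrow k!\,\Big(\frac1q\iint g_{s\Sigma+(1-s)\widehat\Sigma}(v-u)\,\mu(du)\,\nu(dv)\Big)^k\,.
\end{equation}

Take $k=1$, $\mu=\delta_0$ and two disjoint intervals $J$. Along a common subsequence, \eqref{E:lim} holds for two different values of $s$ and for every Dirac mass $\nu$, with the same left hand side. Hence $s\Sigma+(1-s)\widehat\Sigma$ is the same for both values, which forces $\widehat\Sigma=\Sigma$. The limit \eqref{E:lim} thus does not depend on the subsequence, and 1) is proved.

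\smallskip
For 2), let $\chi$ be a finitely supported unit vector and $\chi_n$ its translate by $z_n$. By 1), the moments of $n^{d/2}|\ps{\chi_n}{\psi_n}|^2$ converge to those of the exponential law with mean $g_\Sigma(v)/q$, which is determined by its moments. The variable $n^{d/4}e^{i\theta}\ps{\chi_n}{\psi_n}$ is rotation invariant. It therefore converges to the circular Gaussian law with variance $g_\Sigma(v)/q$. As this holds for every $\chi$, the Cram\'er-Wold theorem gives 2).
\end{proof}

The case $k=1$ is a quenched local limit theorem for the open walk: in almost every environment,
$$
n^{d/2}\,\EE\,|\psi_n(x)|^2-\frac1q\,g_\Sigma\Big(\frac x{\sqrt n}\Big)\longrightarrow0\,,
$$
uniformly for $x/\sqrt n$ in compact sets. In particular $\sum_n\EE\,|\psi_n(x)|^2$ diverges exactly when $d\leq2$, as in P\'olya's theorem, even if the walk without noise is ballistic or localized. The case $k=2$ shows that the standard deviation of $|\psi_n(x)|^2$ is equivalent to its mean. So the local limit theorem, unlike the Central Limit Theorem, cannot hold for individual realizations of the noise.

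\end{document}
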